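\documentclass{amsart}
\usepackage{amssymb}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Morphisms from Complete Intersections]
{Morphisms from Complete Intersections of Small Codimension are Standard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, a nonconstant morphism from a complete intersection of dimension $n$ and codimension at most $n-2$ to a nonsingular complete intersection of dimension $n$ pulls the nonlinear equations of the target back to minimal equations of the source. The bound is sharp. We also find the sharp bound when the target has larger dimension or is a singular hypersurface. It follows that Sheppard's conjecture on morphisms of hypersurfaces holds in full, quadrics included, and that $\P^n$ has a nonconstant morphism to a nonsingular quadric of dimension $q$ exactly when $2q\geq 3n-1$.
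\end{abstract}

\maketitle

\section*{Introduction}

Sheppard proves in \cite{Sh2} that a quintic threefold has no nonconstant morphism to a nonsingular cubic threefold. He presents this as a case of a general expectation: a nonconstant morphism $f:X\to Y$ of hypersurfaces in $\P^N$, with $N\geq4$ and $Y$ nonsingular and not a hyperplane, should be defined by forms of degree $\deg X/\deg Y$. We prove this conjecture as a special case of an optimal result on complete intersections.

We work over an algebraically closed field $k$ of characteristic zero. Let $X\subset\P^{n+c}$ be a complete intersection of dimension $n\geq1$ and codimension $c\geq0$. It may be singular, reducible or nonreduced. Let $Y\subset\P^N$ be the complete intersection of $t\geq1$ forms $G_1,\dots,G_t$, each of degree at least 2. Let $f:X\to Y$ be a morphism with $f^*\O_Y(1)=\O_X(m)$ for some $m\geq1$. If $n\geq 3$ or $c=0$, every nonconstant morphism is of this kind, since $\O_X(1)$ generates $\Pic X$ by \cite[XII, Corollaire 3.7]{SGA2}. The morphism $f$ is finite, and it is given by forms $F=(F_0,\dots,F_N)$ of degree $m$.

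We call $f$ \emph{standard} if $G_1(F),\dots,G_t(F)$ are part of a minimal system of homogeneous generators of the ideal of $X$. In that case $t\leq c$, and the other $c-t$ generators define a complete intersection $X'$. A common zero of the $F_i$ on $X'$ would lie on $X$, so $f$ extends to a morphism $X'\to\P^N$, and $X$ is the scheme-theoretic preimage of $Y$. Set
$$
\delta:=\dim Y-\dim X,\qquad \kappa:=n-\dim f^{-1}(\Sing Y),
$$
where the empty set has dimension $-1$. Thus $\kappa=n+1$ when $Y$ is nonsingular.

\subsection*{Theorem 1}\emph{Assume that $Y$ is nonsingular or that $Y$ is a hypersurface. If
$$\kappa\geq 2\delta+c+3,$$
then $f$ is standard.}
\vspace{.35cm}

The inequality cannot be weakened for any $\delta$ and $c$. Proposition \ref{sharp} gives nonstandard morphisms to quadrics with $\kappa=2\delta+c+2$ in every dimension in which this value of $\kappa$ is possible. The case $c=t=1$, $\delta=0$ of Theorem 1 is the conjecture, with singular targets allowed.

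\subsection*{Theorem 2}\emph{Let $f:X\to Y$ be a nonconstant morphism of hypersurfaces in $\P^N$, $N\geq4$. Assume that $\deg Y\geq2$ and that $\Sing Y$ is empty or has codimension at least 4 in $Y$. Then $f$ is the restriction of an endomorphism $F$ of $\P^N$ with $F^{-1}(Y)=X$. In particular $\deg X=m\deg Y$.}
\vspace{.35cm}

Since 3 does not divide 5, this contains the main theorem of \cite{Sh2}. It also shows that no hypersurface of odd degree in $\P^N$, $N\geq 4$, maps onto a nonsingular quadric of the same dimension. When $c=0$ no morphism is standard, and we obtain the following.

\subsection*{Theorem 3}\emph{If $\P^n$ has a nonconstant morphism to a nonsingular complete intersection of dimension $q$ that is not a linear space, then $2q\geq3n-1$. Conversely, if $n\geq 1$ and $2q\geq3n-1$, then $\P^n$ has a nonconstant morphism to the nonsingular quadric of dimension $q$.}
\vspace{.35cm}

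For instance, every morphism from $\P^4$ to a nonsingular quadric fivefold is constant. Surfaces in $\P^3$ lie just outside the range of Theorem 1, but the same method decides their case.

\subsection*{Theorem 4}\emph{Let $f:X\to Y$ be a morphism of surfaces in $\P^3$ with $f^*\O_Y(1)=\O_X(m)$, $m\geq1$. If $Y$ is nonsingular of degree at least 4, then $f$ is standard. This fails in degrees 2 and 3.}
\vspace{.35cm}

The closest earlier work is Sheppard's. In \cite{Sh1} he obtains the conclusion of Theorem 2 for $Y$ nonsingular of degree at least $N+2$, and for some pairs of degrees with $3\leq\deg Y\leq N+1$. His tool is a Chern class inequality that goes back to Amerik, Rovinsky and Van de Ven \cite{ARV}, and that Beauville \cite{B} applied to endomorphisms. For quadric targets, Paranjape and Srinivas \cite{PS} treat the case where $X$ is a nonsingular quadric, and Schuhmann \cite{Sc} the case where $X$ is a nonsingular cubic threefold. Schuhmann and Amerik \cite{A} also bound $m$ in terms of $X$. For $q=n$, the first half of Theorem 3 follows from Lazarsfeld's theorem \cite{L} on smooth images of $\P^n$. Nonstandard morphisms of plane curves are given by Chen, Lazarsfeld and Moretti in \cite[Example 1.5]{CLM}. Our proofs do not use these results.

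\section{Outline of Proof}

The notation of the Introduction remains in force. Put $r:=n+c+1$, let $A:=k[x_1,\dots,x_r]$ be the coordinate ring of $\P^{n+c}$, and let $\m:=(x_1,\dots,x_r)$. Let $I=(P_1,\dots,P_c)$ be the ideal of $X$, and put $S:=A/I$. The ring $S$ is Cohen--Macaulay of dimension $n+1\geq2$. So $I$ is saturated and sections of $\O_X(m)$ lift to $A$, which gives the forms $F_i$. The ideal $(F_0,\dots,F_N)+I$ is $\m$-primary, and there are forms $H_{il}$ with
\begin{equation}\label{pull}
G_l(F)=\sum_{i=1}^c P_iH_{il},\qquad l=1,\dots,t.
\end{equation}
For $c=t=1$, the form $H_{11}$ defines the residual hypersurface studied in \cite{Sh1, Sh2}.

Suppose that $f$ is not standard. Then the classes of the $G_l(F)$ in the graded vector space $I/\m I$ are linearly dependent, and there is a dependence among those of a single degree. After a linear change among the $G_l$ of that degree, $G_1(F)\in\m I$. So we may assume that all the forms $H_i:=H_{i1}$ lie in $\m$.

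Let $y_0,\dots,y_N$ be the coordinates on $\P^N$, put $s:=N+1+2c$, and define the following vectors in $A^s$:
\begin{align*}
\phi&:=(F_0,\dots,F_N,\ P_1,\dots,P_c,\ H_1,\dots,H_c),\\
g&:=\Big(\frac{\partial G_1}{\partial y_0}(F),\dots,\frac{\partial G_1}{\partial y_N}(F),\ -H_1,\dots,-H_c,\ -P_1,\dots,-P_c\Big),\\
\theta_j&:=\partial\phi/\partial x_j\quad(j=1,\dots,r),\qquad\qquad \gamma:=\sum_{j=1}^r x_j\theta_j.
\end{align*}
They have three properties.
\begin{itemize}
\item[(A)] $g\cdot\theta_j=0$ for every $j$.
\item[(B)] The entries $\gamma_1,\dots,\gamma_s$ of $\gamma$ generate an $\m$-primary ideal.
\item[(C)] The entries $g_1,\dots,g_s$ of $g$ lie in this ideal.
\end{itemize}
Property (A) is the derivative of \eqref{pull} for $l=1$. Each nonzero entry of $\phi$ is a form of positive degree, so by Euler's formula the entries of $\gamma$ and of $\phi$ generate the same ideal. This gives (B), and it gives (C) because $\deg G_1\geq2$. Note that (C) would fail if some $H_i$ were a nonzero constant.

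In Section 2 we add the Koszul differentials of $(x_1,\dots,x_r)$, $g$ and $\gamma$ to get a single differential $D$ on an exterior algebra. Property (A) provides an explicit cycle $u_0$ for $D$. Properties (B) and (C) force every cycle homologous to $u_0$ to have terms of high degree. In Section 3 we show that when $\kappa$ is large, all such terms can be removed by subtracting boundaries. Theorems 1 and 2 and the first part of Theorem 4 come from comparing these two statements. Section 4 contains the examples and the proof of Theorem 3.

\section{Cycles for a Sum of Three Koszul Differentials}

This section uses only (A), (B), (C) and the formula $\gamma=\sum x_j\theta_j$. Its goal is Proposition \ref{lower}.

Let $\Lambda$ be the exterior algebra over $A$ on generators $\xi_1,\dots,\xi_r,\eps_1,\dots,\eps_s$. Write $\Lambda^{p,q}$ for the part of degree $p$ in the $\xi_j$ and degree $q$ in the $\eps_i$, and $z^{p,q}$ for the component of $z\in\Lambda$ in $\Lambda^{p,q}$. We call $p$ the \emph{$\xi$-degree} and $p+q$ the \emph{total degree}. The words even and odd refer to the total degree.

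We identify $A^s$ with $\Lambda^{0,1}$, so that $\theta_j$ and $\gamma$ are elements of $\Lambda$. An element of $\Lambda$ also stands for the operator of left multiplication by it. Let $\xi_j^*$ and $\eps_i^*$ be the contractions, that is, the odd $A$-linear derivations dual to the generators. Define
$$
\alpha:=\sum_j x_j\xi_j^*,\qquad \beta:=\sum_i g_i\eps_i^*,\qquad D:=\alpha+\beta+\gamma.
$$
The operators $\alpha$, $\beta$, $\gamma$ have bidegrees $(-1,0)$, $(0,-1)$, $(0,1)$, and they map $\Lambda$ into $\m\Lambda$. They have square zero and anticommute with each other, since $\beta\gamma+\gamma\beta=g\cdot\gamma=0$ by (A). Hence $D^2=0$. A \emph{cycle} will mean an element of $\ker D$.

The operator $\beta+\gamma$ is pulled back from a Koszul matrix factorization, as in \cite{BGS}, of the polynomial $G_1(y)-\sum U_iV_i$. Adding the terms $U_iV_i$ is the device of Kn\"orrer \cite{Kn}. We will not need the theory of matrix factorizations.

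\begin{lem}\label{cycle}
The element $u_0:=\exp\big(-\sum_j\xi_j\theta_j\big)$ is a cycle. It lies in $\bigoplus_p\Lambda^{p,p}$, and $u_0^{0,0}=1$.
\end{lem}
\begin{proof}
The element $\Theta:=\sum\xi_j\theta_j\in\Lambda^{1,1}$ is central and nilpotent. We have $\alpha\Theta=\gamma$, and $\beta\Theta=0$ by (A). Since $\alpha$ and $\beta$ are derivations, $\alpha u_0=-\gamma u_0$ and $\beta u_0=0$.
\end{proof}

Exactness of $\beta$ allows us to lower the $\xi$-degree of this cycle.

\begin{lem}\label{trunc}
Let $M\subset\Lambda$ be a bigraded submodule that contains $u_0$ and is stable under $\alpha$, $\beta$, $\gamma$. Let $a\geq0$, and assume that the complex $(M,\beta)$ is exact at $M^{p,q}$ whenever $q>a$. Then there is an even cycle $u\equiv u_0\pmod{\m\Lambda}$ of $\xi$-degree at most $a$.
\end{lem}
\begin{proof}
We start from $u=u_0$ and modify it. At each stage $u$ will be an even cycle in $M$, congruent to $u_0$, with $u^{p,q}=0$ for $q<p$.

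Among the nonzero components $u^{p,q}$, take those with $p$ largest, and of these the one with $q$ smallest. If $p\leq a$ we are done. Otherwise $q\geq p>a$. The component of $Du=0$ in bidegree $(p,q-1)$ reads
$$
\alpha u^{p+1,q-1}+\beta u^{p,q}+\gamma u^{p,q-2}=0,
$$
and its first and last terms vanish. So $u^{p,q}=\beta v$ for some $v\in M^{p,q+1}$. Replace $u$ by $u-Dv$. This removes the component in bidegree $(p,q)$, and otherwise affects only bidegrees $(p,q+2)$ and $(p-1,q+1)$. The conditions on $u$ are preserved. At the next stage either $p$ is smaller, or $p$ is the same and $q$ is larger. As $q\leq s$, the process ends.
\end{proof}

For the differential $\alpha+\gamma$ no such lowering is possible. The next lemma is a form of Wiebe's lemma on transition determinants \cite{W}.

\begin{lem}\label{wiebe}
If $w\in\Lambda$ satisfies $(\alpha+\gamma)w=0$ and $w^{0,0}\notin\m$, then $w^{r,r}\neq0$.
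\end{lem}
\begin{proof}
Both $\alpha$ and $\gamma$ raise $q-p$ by one, so we may replace $w$ by $\sum_{p=0}^r w^{p,p}$. By (B), the entries of $\gamma$ generate an ideal of grade $r$. Hence the Koszul complex $(\Lambda,\gamma)$ is exact at $\Lambda^{p,q}$ for $q<r$, cf.\ \cite[Theorem 17.4]{E}.

Suppose $w^{r,r}=0$, and let $p<r$ be largest with $w^{p,p}\neq0$. Then $\gamma w^{p,p}=0$. So $p>0$ and $w^{p,p}=\gamma v$ for some $v\in\Lambda^{p,p-1}$. The element $w-(\alpha+\gamma)v$ satisfies the hypotheses of the lemma, and it lies in the sum of the $\Lambda^{i,i}$ with $i<p$. Repeating the step, we reach $w=0$, which contradicts $w^{0,0}\notin\m$.
\end{proof}

We now use (C) to pass from $D$ to $\alpha+\gamma$. Write $g_i=\sum_l b_{il}\gamma_l$ with $b_{il}\in A$. The operators $\xi_j$ and $\eps_l^*$ all anticommute and have square zero. So there is a homomorphism of $A$-algebras
$$
\rho:\Lambda\longrightarrow\End_A(\Lambda),\qquad \rho(\xi_j)=\xi_j,\qquad \rho(\eps_i)=\sum_l b_{il}\eps_l^*.
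$$
Let $\nu$ be the nilpotent operator $\sum_{i,l}b_{il}\eps_l^*\eps_i^*$. For an even element $z=\sum_i z_{2i}$, where $z_{2i}$ has total degree $2i$, define
$$
\check z:=\sum_i(-1)^iz_{2i},\qquad T_z:=\rho(\check z)\circ\exp(\nu).
$$

\begin{lem}\label{inter}
If $z$ is an even cycle, then $(\alpha+\gamma)\,T_z=T_z\,D$.
\end{lem}
\begin{proof}
Put $\beta':=\rho(\gamma)=\sum_{i,l}\gamma_ib_{il}\eps_l^*$. From $\eps_i^*\gamma+\gamma\eps_i^*=\gamma_i$ we get
$$
\eps_l^*\eps_i^*\gamma-\gamma\,\eps_l^*\eps_i^*=\gamma_i\eps_l^*-\gamma_l\eps_i^*,
$$
and therefore $\nu\gamma-\gamma\nu=\beta'-\beta$. Since $\nu$ commutes with $\alpha$, $\beta$ and $\beta'$, it follows that $\exp(\nu)\gamma=(\gamma+\beta'-\beta)\exp(\nu)$, and so
\begin{equation}\label{first}
\exp(\nu)\,D=(\alpha+\gamma+\beta')\exp(\nu).
\end{equation}

Next we claim that for $y\in\Lambda$ of total degree $h$,
\begin{equation}\label{comm}
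(\alpha+\gamma)\rho(y)-(-1)^h\rho(y)(\alpha+\gamma)=\rho\big((\alpha+\beta)y\big).
\end{equation}
Both sides equal $x_j$ when $y=\xi_j$, and both equal $g_i=\sum_l b_{il}\gamma_l$ when $y=\eps_i$. Both sides are $A$-linear in $y$ and obey the same signed Leibniz rule for products. This proves the claim.

The equation $Dz=0$ says that $(\alpha+\beta)z_{2i+2}=-\gamma z_{2i}$ for all $i$. Hence $(\alpha+\beta)\check z=\gamma\check z=\check z\gamma$. Applying \eqref{comm} to $\check z$ gives
$$
(\alpha+\gamma)\rho(\check z)=\rho(\check z)(\alpha+\gamma+\beta').
$$
Together with \eqref{first}, this is the assertion.
\end{proof}

\begin{prop}\label{lower}
Let $u\equiv u_0\pmod{\m\Lambda}$ be an even cycle of $\xi$-degree at most $a$. Then
\begin{itemize}
\item[(1)] $r\leq 2a$.
\item[(2)] $u$ has a nonzero component of total degree at least $2r$. In particular $2r\leq a+s$.
\end{itemize}
\end{prop}
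\begin{proof}
Let $z$ be either $u$ or $u_0$, and put $w:=T_z(u)$. By Lemma \ref{inter}, $(\alpha+\gamma)w=0$.

Let $\mathfrak n\subset\Lambda$ be the ideal generated by $\m$ and the $\xi_j$. Both $u$ and $\check z$ are congruent to 1 modulo $\mathfrak n$. The operator $\exp(\nu)$ preserves $\mathfrak n$ and fixes 1, and $\rho(\check z)-1$ maps $\Lambda$ into $\mathfrak n$. So $w\equiv1\pmod{\mathfrak n}$. By Lemma \ref{wiebe}, $w^{r,r}\neq0$.

Take $z=u$. Then $T_z$ raises the $\xi$-degree by at most $a$, so $w$ has $\xi$-degree at most $2a$. This proves (1).

Take $z=u_0$. For $y\in\Lambda^{p,p}$ the operator $\rho(y)$ has bidegree $(p,-p)$, so $\rho(\check z)$ preserves the total degree. Since $\nu$ lowers it, $T_z$ does not raise it. This proves (2).
\end{proof}

\section{Morphisms Between Complete Intersections}

We return to a nonstandard morphism $f$ and the vectors attached to it in Section 1. Assume $\kappa\geq1$, and put
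\begin{equation}\label{defa}
a:=n+\delta+c+2-\kappa.
\end{equation}
We have $a\geq1$, because $\delta\geq0$ and $\kappa\leq n+1$. In Section 3.1 we construct a cycle of $\xi$-degree at most $a$. Section 3.2 proves Theorems 1 and 2, and Section 3.3 deals with surfaces.

\subsection{An Exactness Result}

Let $E$ be the free $S$-module on $\eps_1,\dots,\eps_{s-c}$. Its rank is $s-c=N+1+c$. For $l=1,\dots,t$, let $\beta_l$ be the contraction on $\bigwedge E$ with the vector
$$
\Big(\frac{\partial G_l}{\partial y_0}(F),\dots,\frac{\partial G_l}{\partial y_N}(F),\ -H_{1l},\dots,-H_{cl}\Big).
$$
These vectors are the rows of a map $\psi:E\to S^t$. For $t=1$ the next lemma is the usual depth sensitivity of the Koszul complex, and this is the only case needed for Theorems 2 and 4.

\begin{lem}\label{exact}
If $q>a$ and $z\in\bigwedge^qE$ is killed by each of $\beta_1,\dots,\beta_t$, then $z=\beta_1\beta_2\cdots\beta_tz'$ for some $z'\in\bigwedge^{q+t}E$.
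\end{lem}
\begin{proof}
Let $J\subset S$ be the ideal of $t\times t$ minors of the matrix $\big(\frac{\partial G_l}{\partial y_i}(F)\big)$. Its zero set in $\Spec S$ is the affine cone over $f^{-1}(\Sing Y)$, or the origin if that set is empty. As $S$ is Cohen--Macaulay, $J$ has grade $\kappa$. The map $\psi$ is surjective away from $V(J)$. Put
$$
\ell:=(s-c)-t+1=n+\delta+c+2,
$$
so that $a=\ell-\kappa$.

Suppose first that $q\geq\ell$. Away from $V(J)$, the common kernel of the $\beta_l$ is the exterior algebra of $\ker\psi$, which is locally free of rank $\ell-1$. So $z$ is supported on $V(J)$. Since $\kappa\geq1$, we get $z=0$.

Now suppose $q<\ell$. Write $\Sigma_i:=\Sym^i(S^t)$. The generalized Koszul complex $\mathcal C^q$ of $\psi$, described in \cite[Section A2.6]{E}, has the form
\begin{multline*}
0\to\textstyle\bigwedge^{s-c}E\otimes\Sigma_{\ell-1-q}^*\to\cdots\to\bigwedge^{q+t+1}E\otimes\Sigma_1^*\to\bigwedge^{q+t}E\\
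\xrightarrow{\ \beta_1\cdots\beta_t\ }\textstyle\bigwedge^qE\xrightarrow{(\beta_1,\dots,\beta_t)}\bigwedge^{q-1}E\otimes\Sigma_1\to\cdots\to\Sigma_q\to0.
\end{multline*}
It consists of free modules in homological degrees $\ell,\dots,0$, with $\bigwedge^qE$ in degree $q$, and it is exact wherever $\psi$ is surjective. So its homology is supported on $V(J)$, and there is a spectral sequence of local cohomology $H^i_J(\mathcal C^q_h)\Rightarrow H_{h-i}(\mathcal C^q)$. The terms with $i<\kappa$ or $h>\ell$ vanish. Hence $\mathcal C^q$ is exact in degrees greater than $\ell-\kappa=a$, and in particular at $\bigwedge^qE$.
\end{proof}

\begin{prop}\label{upper}
There is an even cycle $u\equiv u_0\pmod{\m\Lambda}$ of $\xi$-degree at most $a$.
\end{prop}
\begin{proof}
Let $\eta_1,\dots,\eta_c$ denote the last $c$ of the generators $\eps_i$, so that $\beta\eta_i=-P_i$. Let $K\subset\Lambda$ be the ideal generated by the $P_i$ and the $\eta_i$. It is stable under $\alpha$, $\beta$, $\gamma$. The quotient $\overline\Lambda:=\Lambda/K$ is the exterior algebra over $S$ on the $\xi_j$ and $\eps_1,\dots,\eps_{s-c}$. The contractions $\beta_l$ act on it, and $\beta$ induces $\beta_1$.

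The complex $(\Lambda,\beta)$ is the tensor product of the Koszul complex of $-P_1,\dots,-P_c$ with a bounded complex of free $A$-modules. The first factor is a resolution of $S$. So $(\Lambda,\beta)\to(\overline\Lambda,\beta_1)$ is a quasi-isomorphism, and $(K,\beta)$ is exact.

Let $\overline M\subset\overline\Lambda$ be the common kernel of $\beta_2,\dots,\beta_t$, and let $M\subset\Lambda$ be its preimage. If $t=1$, then $M=\Lambda$. We check the hypotheses of Lemma \ref{trunc} for $M$.

Differentiating \eqref{pull} gives
$$
\beta_l(\theta_j)=\frac{\partial\, G_l(F)}{\partial x_j}-\sum_iH_{il}\frac{\partial P_i}{\partial x_j}=\sum_iP_i\frac{\partial H_{il}}{\partial x_j}=0\quad\text{in }S.
$$
So $\beta_l$ kills the images of $u_0$ and $\gamma$ in $\overline\Lambda$. Therefore $u_0\in M$, and $\beta_l$ anticommutes with multiplication by $\gamma$, as well as with $\alpha$ and $\beta_1$. It follows that $M$ is a bigraded submodule stable under $\alpha$, $\beta$, $\gamma$.

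Let $z\in\overline M^{p,q}$ with $q>a$ and $\beta_1z=0$. Apply Lemma \ref{exact} to the coefficient of each monomial in the $\xi_j$. We get $z=\beta_1(\beta_2\cdots\beta_tz')$, and $\beta_2\cdots\beta_tz'$ lies in $\overline M$. So $(\overline M,\beta_1)$ is exact for $q>a$. Since $M/K=\overline M$ and $(K,\beta)$ is exact, the same is true of $(M,\beta)$.
\end{proof}

\subsection{Proofs of Theorems 1 and 2}

\begin{proof}[Proof of Theorem 1]
Suppose that $\kappa\geq2\delta+c+3$ and $f$ is not standard. Apply Proposition \ref{lower} to the cycle of Proposition \ref{upper}.

If $Y$ is nonsingular, then $\kappa=n+1$ and $a=\delta+c+1$. The inequality $r\leq2a$ reads $n+c+1\leq2(\delta+c+1)$, that is, $\kappa\leq2\delta+c+2$.

For any $Y$ we have $s=n+\delta+t+1+2c$, and the inequality $2r\leq a+s$ becomes
\begin{equation}\label{anyt}
\kappa\leq2\delta+c+t+1.
\end{equation}
If $Y$ is a hypersurface, this again says $\kappa\leq2\delta+c+2$. In both cases the hypothesis is contradicted.
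\end{proof}

\begin{proof}[Proof of Theorem 2]
Here $n=N-1\geq3$, so $f^*\O_Y(1)=\O_X(m)$ with $m\geq1$, and $f$ is finite. Thus $\dim f^{-1}(\Sing Y)\leq\dim\Sing Y\leq n-4$, and $\kappa\geq4$. Theorem 1 applies with $\delta=0$ and $c=t=1$, so $G_1(F)$ generates the ideal of $X$. A common zero of the $F_i$ in $\P^N$ would therefore lie on $X$, where there is none. Hence $F$ is an endomorphism of $\P^N$ with $F^{-1}(Y)=X$.
\end{proof}

\begin{rem}
If $Y$ is singular and $t\geq2$, then \eqref{anyt} still shows that $f$ is standard when $\kappa\geq2\delta+c+t+2$. We do not know whether the bound of Theorem 1 holds in this case.
\end{rem}

\subsection{Morphisms Between Surfaces}

\begin{proof}[Proof of Theorem 4]
Let $d:=\deg X$ and $e:=\deg Y$, and suppose that $f$ is not standard. We have $r=4$, $s=6$, $\kappa=3$ and $a=2$. Let
$$
(w_1,\dots,w_6):=(m,\ m,\ m,\ m,\ d,\ em-d),
$$
so that $\phi_i$ is a form of degree $w_i$ and $g_i$ is a form of degree $em-w_i$. Give $\Lambda$ a further grading, called weight, in which
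$$
\operatorname{wt}x_j=1,\qquad \operatorname{wt}\xi_j=1-\frac{em}2,\qquad \operatorname{wt}\eps_i=\frac{em}2-w_i.
$$
Then $u_0$ has weight 0, and each of $\alpha$, $\beta$, $\gamma$ raises the weight by $em/2$. As $t=1$, the module $M$ in Proposition \ref{upper} is $\Lambda$. So every element $v$ in the proof of Lemma \ref{trunc} can be chosen of weight $-em/2$, and the resulting cycle $u$ has weight 0.

By Proposition \ref{lower}(2), $u^{p,q}\neq0$ for some $p\leq2$ and $q\leq6$ with $p+q\geq8$. Thus $u^{2,6}\neq0$. A monomial $\xi_i\xi_j\eps_1\cdots\eps_6$ has weight
$$
(2-em)+(3em-4m-em)=2+(e-4)m.
$$
Its coefficient in $u$ is therefore a form of degree $(4-e)m-2$. Some such coefficient is nonzero, so $e\leq3$.

Nonstandard morphisms are given for $e=2$ by Proposition \ref{sharp} with $\delta=0$, $c=1$, $n=2$, and for $e=3$ by Example \ref{klein}.
\end{proof}

\section{Nonstandard Morphisms}

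For $j\geq1$, let $Q\subset\P^{3j-1}$ be the nonsingular quadric $\sum_{i=1}^j(y_iy_i''-y_i'^{\,2})=0$. Taking $j$ copies of the parametrization of a conic gives a morphism
\begin{equation}\label{join}
\varphi_j=(x_1^2,\ x_1x_2,\ x_2^2,\ \dots,\ x_{2j-1}^2,\ x_{2j-1}x_{2j},\ x_{2j}^2):\P^{2j-1}\longrightarrow Q.
\end{equation}

\begin{prop}\label{sharp}
Let $\delta\geq0$, $c\geq0$ and $n\geq2\delta+c+1$. There is a nonstandard morphism $f:X\to Y$ with $m=2$ and $\kappa=2\delta+c+2$, where $X$ is an $n$-dimensional complete intersection of $c$ quadrics and $Y$ is a quadric of dimension $n+\delta$. If $n=2\delta+c+1$, then $X$ and $Y$ are nonsingular.
\end{prop}
\begin{proof}
First let $n=2\delta+c+1$, and take $j:=\delta+c+1$. Choose coordinates in which the equation of $Q$ is
$$
G(y_0,\dots,y_N)-\sum_{i=1}^cU_iV_i,\qquad N=3j-2c-1.
$$
Then $G$ defines a nonsingular quadric $Y\subset\P^N$ of dimension $3\delta+c+1=n+\delta$. The subscheme $C:=Q\cap V(U_1,\dots,U_c)$ has codimension $c$ in $Q$. It is a cone over $Y$ whose vertex $L$ has dimension $c-1$, and $C\setminus L$ is nonsingular.

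The special orthogonal group acts transitively on $Q$. Compose $\varphi_j$ with a general element of it, and apply Kleiman's transversality theorem \cite[Theorem III.10.8]{H}. Since $(2j-1)+(c-1)<3j-2=\dim Q$, the preimage of $L$ is empty. The preimage $X$ of $C$ is then nonsingular of codimension $c$ in $\P^{2j-1}$. It is cut out by $c$ quadrics and has dimension $2j-1-c=n$. Projection from $L$ gives a morphism $f:X\to Y$ with $m=2$ and $\kappa=n+1$. It is not standard, because $G(F)$ has degree 4 and the ideal of $X$ has no minimal generator of that degree.

To increase $n$ by $h$, adjoin variables $z_1,\dots,z_h$ to the source, append $z_1^2,\dots,z_h^2$ to $F$, and keep the equations of $X$ and $Y$. Both become cones. The preimage of $\Sing Y$ is the vertex of $X$, of dimension $h-1$, so $\kappa$ does not change.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Replacing the ambient space of the target by its linear span, we may assume that its equations have degree at least 2. A morphism from $\P^n$ is not standard, since $c=0<t$. So Theorem 1 gives $n+1\leq2(q-n)+2$, that is, $2q\geq3n-1$.

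A nonsingular quadric embeds in those of larger dimension, so for the converse it is enough to treat the least $q$ allowed. If $n=2j-1$, this is $q=3j-2$, and we use \eqref{join}. If $n=2j$, it is $q=3j$. In this case we append the two coordinates $x_{2j+1}^2$ and $0$ to \eqref{join}, and add the product of the two new target coordinates to the equation of $Q$.
\end{proof}

\begin{exam}\label{klein}
Consider Klein's tetrahedral forms \cite{Kl}
$$
\Phi_\pm(x,y):=x^4\pm2\sqrt{-3}\,x^2y^2+y^4,\qquad \tau(x,y):=xy(x^4-y^4).
$$
They satisfy $\Phi_+^3-\Phi_-^3=12\sqrt{-3}\,\tau^2$, and $\Phi_+$, $\Phi_-$ have no common zero on $\P^1$. So
$$
F:=\big(\Phi_+(x_1,x_2),\ -\Phi_-(x_1,x_2),\ -\Phi_+(x_3,x_4),\ \Phi_-(x_3,x_4)\big)
$$
is an endomorphism of $\P^3$, and
$$
F_0^3+F_1^3+F_2^3+F_3^3=12\sqrt{-3}\,\big(\tau(x_1,x_2)-\tau(x_3,x_4)\big)\big(\tau(x_1,x_2)+\tau(x_3,x_4)\big).
$$
Hence $F$ maps the nonsingular sextic surface $\tau(x_1,x_2)=\tau(x_3,x_4)$ onto the Fermat cubic surface. Here $m=4$, so a standard morphism would have a source of degree 12.
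\end{exam}

\begin{rem}
The assumption on the characteristic is needed. In characteristic $p$, the Frobenius endomorphism of a nonsingular hypersurface defined over $\mathbb F_p$ violates Theorem 2. In characteristic 2, the forms $x_1^2,\dots,x_6^2$ and $x_1x_2+x_3x_4+x_5x_6$ map $\P^5$ onto a nonsingular quadric fivefold, contrary to Theorem 3. This map underlies Tango's construction in \cite{T}.
\end{rem}

\end{document}
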